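\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{cor}{Corollary}
\newtheorem*{question}{Question}

\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\Sc}{\Sigma^{\mathrm c}}

\title{Subgroups of finitely presented nilpotent-by-abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\section{Introduction}

This work was prompted by the paper \cite{groves} of Groves on subdirect products of finitely presented metabelian groups. There, finite presentation turns out to be a matter of general position: it fails only when two characters, drawn from the complements of the Bieri-Strebel invariants of the factors, cancel on the subdirect product. That paper and the theory on which it rests descend from the theorem of Baumslag \cite{baumslag} and Remeslennikov \cite{rem} that every finitely generated metabelian group embeds in a finitely presented one. Their theorem raised a basic question: which soluble groups are subgroups of finitely presented soluble groups? A finitely generated subgroup of a finitely presented group is recursively presented, and Higman's theorem \cite{higman} suggests that there may be no other restriction. But the usual proofs of Higman's theorem produce groups with non-abelian free subgroups. Here we use general position to prove the soluble analogue for all nilpotent-by-abelian groups.

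The closest earlier result is that of Thomson \cite{thomson}, who embedded finitely generated soluble linear groups in finitely presented ones. Recursion theory plays no part in that case, or in the metabelian case. It must play a part in ours, since P.~Hall \cite{hall54} found uncountably many finitely generated centre-by-metabelian groups. Kharlampovich \cite{kh} showed that finitely presented nilpotent-by-abelian groups can simulate machines (see also \cite{kms}) but, as far as we know, no embedding theorem of Higman's type has been available even for centre-by-metabelian groups. For the different problem in which presentations are taken relative to a soluble variety, see \cite{kukin} and the survey \cite{ks}.

Several of our tools are borrowed. The coding of machines by integers is due to Minsky \cite{minsky} and Conway \cite{conway}; Aanderaa and Cohen \cite{ac} used a similar coding to prove Higman's theorem. Expressing the steps of a machine by commutation relations goes back to \cite{kh}. Lemma \ref{fp} adapts an argument of Bieri and Strebel \cite{bsval}, and the triangular groups of Section 6 are modelled on the group of Abels \cite{abels}.

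\section{Statement of results}

A countable group is {\em recursively presented} if it has a presentation with a recursively enumerable set of relators. The main result of the paper is the following.

\begin{thma}
A finitely generated nilpotent-by-abelian group can be embedded in a finitely presented nilpotent-by-abelian group if and only if it is recursively presented.
\end{thma}

There are two obstacles. Infinitely many relators must be deduced from finitely many, and finitely many relators must also force the new group to be soluble. The second obstacle has nothing to do with recursion, and we treat it separately.

All actions are on the right. If a group $Q$ acts on a group $V$ then we call $V$ a {\em $Q$-group}; it is {\em finitely generated} as such if it is generated by finitely many orbits. Throughout, $Q$ is a finitely generated abelian group and $c\ge1$.

\begin{thmb}
Let $V$ be a finitely generated $Q$-group which is nilpotent of class at most $c$. Then there exist a finitely presented nilpotent-by-abelian group $S$, a normal subgroup $Y$ of $S$ having class at most $c$, and a homomorphism $\pi$ from $S$ onto a group containing $V\rtimes Q$, such that $V\le \pi(Y)$.
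\end{thmb}

\begin{cor}
\begin{enumerate}
\item A finitely generated soluble group which is virtually nilpotent-by-abelian embeds in a finitely presented soluble group if and only if it is recursively presented.
\item For each $c$ there is a finitely presented nilpotent-by-abelian group containing every countable recursively presented nilpotent group of class at most $c$. In particular, there is a finitely presented soluble group containing every countable abelian group.
\end{enumerate}
\end{cor}

The analogue of Theorem A is false for two neighbouring classes. Finitely presented centre-by-metabelian groups are residually finite \cite{grovescbm}, and so do not contain all recursively presented groups of their own kind. Finitely presented abelian-by-polycyclic groups are virtually metanilpotent \cite{brw}, and so do not contain $\Z\wr H$ when $H$ is polycyclic but not virtually nilpotent. Our methods leave the general soluble case open.

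\begin{question}
Does every finitely generated recursively presented soluble group embed in a finitely presented soluble group? Does $\Z\wr(\Z\wr\Z)$?
\end{question}

\section{Polynomial maps}

Let $M$ be an additive abelian group and let $V$ be nilpotent of class at most $c$, with lower central series $\gamma_j=\gamma_j(V)$. For $f:M\to V$ and $a\in M$ put $(\partial_af)(x)=f(x)^{-1}f(x+a)$. We say that $f$ has {\em degree at most $e$} if all its $(e+1)$-fold differences are trivial. For $e\ge1$, let $\cP_e(M,V)$ be the set of maps whose $k$-fold differences take values in $\gamma_{\lceil k/e\rceil}$ for every $k\ge1$. These maps have degree at most $ce$. We need three facts.

\begin{enumerate}
\item[(a)] $\cP_e(M,V)$ is a group under pointwise multiplication. It increases with $e$, is respected by affine substitutions in $M$ and by homomorphisms of $V$, and contains every map of degree at most $e$ with values in an abelian subgroup of $V$.
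\item[(b)] If $f\in\cP_e(M,V)$, $n>ce$ and $x,a_1,\dots,a_n\in M$, then each of the $2^n$ values $f(x+\sum_{s\in T}a_s)$, $T\subseteq\{1,\dots,n\}$, is a word in the others. The word does not depend on $f$, $x$ or the $a_s$.
\item[(c)] $\cP_e(M,V)$ has a central series of length at most $c(ce+1)$ which is invariant under the affine automorphisms of $M$. Each factor embeds equivariantly in some $\Hom(M^{\otimes k},\gamma_j/\gamma_{j+1})$ with $0\le k\le ce$, on which an affine automorphism acts through its linear part.
\end{enumerate}

The first assertion of (a) is the theorem of Lazard and Leibman; see \cite{leibman} or \cite[Section 6]{gt}. The rest of (a) is immediate. For (b), write out the equation $(\partial_{a_1}\cdots\partial_{a_n}f)(x)=1$; each of the $2^n$ values occurs exactly once. For (c), filter first by the subgroups of maps with values in $\gamma_j$. Each factor is central and consists of maps $M\to\gamma_j/\gamma_{j+1}$, which we filter by degree. The $k$-fold differences of such a map of degree at most $k$ are constant, and are additive in each of $a_1,\dots,a_k$.

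\begin{lemma}\label{loop}
Let $X$ generate $V$ and put $D=c^c$. If $f\in\cP_1(\Z,V)$ and $f(0)=f(1)=1$, then $f$ is a product of conjugates, by elements of $V$, of maps $t\mapsto x^{\pm\binom tk}$ with $x\in X$ and $2\le k\le D$.
\end{lemma}

\begin{proof}
Let $L$ be the group of all such products. Its elements are trivial at $0$ and $1$. Suppose that $j\le c$ and that $f\in\cP_{c^{j-1}}(\Z,V)$ takes values in $\gamma_j$ and is trivial at $0$ and $1$. Modulo $\gamma_{j+1}$, Newton's formula gives $f(t)\equiv\prod_{k=2}^{c^j}g_k^{\binom tk}$ with $g_k\in\gamma_j$. Each $g_k$ is congruent to a product of commutators $[x_1,\dots,x_j]^{\pm1}$ with $x_i\in X$, and
$$[x_1,\dots,x_j]^{\binom tk}\equiv\big[x_1^{\binom tk},x_2,\dots,x_j\big].$$
The right side belongs to $L\cap\cP_{c^j}(\Z,V)$. So we can multiply $f$ by an element of $L$ to obtain a map satisfying the same conditions with $j+1$ in place of $j$. After $c$ steps we reach the trivial map.
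\end{proof}

\section{Bieri-Strebel invariants}

Let $\Theta$ be a free abelian group of finite rank and $M$ a finitely generated $\Z\Theta$-module. We follow the conventions of \cite{groves}. Thus $\Sigma(M)$ is the set of $\chi\in\Hom(\Theta,\mathbb R)$ for which $M$ is annihilated by an element $1+\sum n_\theta\theta$ with $\chi(\theta)>0$ whenever $n_\theta\ne0$. Its complement $\Sc(M)$ is a closed cone, containing $0$ if $M\ne0$. We use two standard results, from \cite{bgberg,bsgeomab,bsgeomnilp}; they are collected in \cite[Section 4]{groves}.

\begin{enumerate}
\item[(d)] Each non-zero element of $\Sc(M)$ is induced by a real valuation of the ring $\Z\Theta/\mathrm{Ann}(M)$ which is non-negative on $\Z$.
\item[(e)] $M$ is finitely generated over a subgroup $\Theta_0\le\Theta$ if and only if no non-zero element of $\Sc(M)$ vanishes on $\Theta_0$. In that case the complement of the invariant over $\Theta_0$ consists of the restrictions of the elements of $\Sc(M)$.
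\end{enumerate}

A cone is {\em $k$-tame} if no non-empty sum of at most $k$ of its non-zero elements is zero.

\begin{lemma}\label{fp}
Let $P$ be a finitely generated $\Theta$-group which is nilpotent of class at most $c$. If $\Sc(P/P')$ is $(c+1)$-tame then $P\rtimes\Theta$ is finitely presented.
\end{lemma}

\begin{proof}
Identify $\Theta$ with $\Z^d\subseteq\mathbb R^d$, and characters with vectors by means of the inner product. Let $X$ be a finite generating set for the $\Theta$-group $P$. For $F\subseteq\mathbb R^d$ write $X^F=\{x^\theta:x\in X,\ \theta\in F\cap\Theta\}$, and let $B_r$ be the closed ball of radius $r$ about $0$.

By tameness and compactness there is $\epsilon\in(0,1/2]$ such that the convex hull of any $c+1$ unit vectors of $-\Sc(P/P')$ is at distance at least $2\epsilon$ from $0$. Let $O$ be the open $\epsilon$-neighbourhood, in the unit sphere, of the set of these vectors. Then for any $c+1$ elements $o_i$ of $O$ there is a unit vector $e$ with $(e,o_i)\ge\epsilon$ for all $i$.

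If $o\notin O$ is a unit vector then $-o\in\Sigma(P/P')$. So the elements $x^\theta$ with $(o,\theta)<0$ generate $P/P'$, and therefore generate $P$. Thus each $x\in X$ is a word in $X^F$ for some finite $F$ on which $(o,\cdot)$ is negative. By compactness, finitely many such relations serve for all $o\notin O$. Moreover there are $\delta,\rho>0$ such that, for each $o\notin O$, one of the sets $F$ used has $(o,\theta)\le-\delta$ and $|\theta|\le\rho$ for all $\theta\in F$. Let $P_1$ be the $\Theta$-group with generators $X$ defined by these relations.

Put $r_0=\rho^2/2\delta$. If $\phi\in\Theta$ has $|\phi|>r_0$ and $\phi/|\phi|\notin O$, then $|\phi+\theta|<|\phi|$ for all $\theta$ in the corresponding $F$. By induction on $|\phi|$ it follows that, in $P_1$,
$$\langle X^{B_r}\rangle=\langle X^{C_r}\rangle,\qquad\text{where } C_r=\{\phi\in B_r: |\phi|\le r_0\text{ or }\phi/|\phi|\in O\}.$$
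Take any $c+1$ points of $C_r$, and choose $e$ for those of their directions which lie in $O$. Each of the points is within $\max\{r\sqrt{1-\epsilon^2},\,r_0+\epsilon r\}$ of $\epsilon re$. So there is $r_1$ such that, for $r\ge r_1$, any $c+1$ points of $C_r$ lie in a translate of $B_{r-1}$ by an element of $\Theta$.

Let $k\le c+1$ and let $L$ be the $\Theta$-invariant normal subgroup of $P_1$ generated by the simple commutators of weight $k$ in $X^{B_{r_1}}$. If $r\ge r_1$ and $L$ contains all such commutators in $X^{B_{r-1}}$, then it contains those in $X^{C_r}$, and so contains $\gamma_k(\langle X^{B_r}\rangle)$. By induction, $L=\gamma_k(P_1)$.

Hence $(P_1/\gamma_{c+1}(P_1))\rtimes\Theta$ is finitely presented, and the modules $\gamma_k(P_1)/\gamma_{k+1}(P_1)$ with $k\le c$ are finitely generated, so Noetherian. This group therefore has the maximal condition on normal subgroups, and its quotient $P\rtimes\Theta$ is finitely presented.
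\end{proof}

The ring in the next lemma is an elaboration of Baumslag's \cite{baumslag}. Part 3 is the calculation which \cite{groves} makes for a subdirect product, applied to the diagonal of $\Theta^k$.

\begin{lemma}\label{ring}
Let $Q_0$ be free abelian of finite rank and let $\kappa\ge1$. There exist a commutative ring $R\supseteq\Z Q_0$, a free abelian group $\Theta$ of finite rank and a ring epimorphism $\Z\Theta\to R$ such that:
\begin{enumerate}
\item there is a $\Z Q_0$-linear map $\tau:R\to\Z Q_0$ with $\tau(1)=1$;
\item the cone $\Lambda=\Sc(R)$ is $\kappa$-tame;
\item for $0\le k\le\kappa$, the module $R^{\otimes k}$ is finitely generated under the diagonal action of $\Theta$, and $\Sc(R^{\otimes k})$ lies in the set $\Lambda_k$ of sums of $k$ elements of $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define monic polynomials by $f_0(z)=z$ and $f_{j+1}=1+f_0\cdots f_j$. Let $x_1,\dots,x_d$ be a basis of $Q_0$, and let $z$ range over the elements $t$, $t+x_i$, $t+x_i^{-1}$ of $\Z Q_0[t]$. Form $R$ by inverting all $f_j(z)$ with $0\le j\le\kappa$, and let $\Theta$ have a basis mapping to these units. They and their inverses generate $R$. As they are monic in $t$, the ring $R$ embeds in $\Z Q_0((t^{-1}))$, and we take $\tau$ to be the coefficient of $t^0$.

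Let $v$ be a valuation as in (d) and fix $z$. If $v(z)<0$ then every $v(f_j(z))$ is negative. Otherwise all are non-negative, and at most one is positive because $f_j\equiv1\pmod{f_i}$ for $i<j$. Now suppose that at most $\kappa$ such valuations have zero sum on $\Theta$. For some $j$, none of them is positive at $f_j(z)$, and so none is negative there. Hence all are non-negative at every $f_j(z)$, and so vanish there. This holds for each $z$, which proves part 2.

Over $\Theta^k$ the module $R^{\otimes k}$ is cyclic, and from the definition the complement of its invariant lies in $\Lambda\times\dots\times\Lambda$. Part 3 now follows from part 2 and (e).
\end{proof}

\section{Proof of Theorem A}

In this section we assume Theorem B, whose proof is independent of it.

\begin{lemma}\label{machine}
Let $\mathcal L$ be a non-empty recursively enumerable set of words over a finite alphabet. There is an integer $d\ge1$ whose residue classes can be divided into {\em active} and {\em halting} classes, some being also marked as {\em starting} classes, with the following properties.
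\begin{enumerate}
\item Each active class $j$ has a positive rational $r_j$, and a label $o_j$ which is a letter or is empty. For $n$ in this class, $\sigma(n)=r_jn$ is an integer. The partial map $\sigma$ has no periodic points.
\item The $\sigma$-orbit of each integer in a starting class reaches a halting class. The words spelt by the labels along these orbits are exactly those of $\mathcal L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use a register machine \cite{minsky}. Its instructions add $1$ to a register, or test a register and subtract $1$ if it is non-zero, or print a letter, or halt. There is such a machine which, started with arbitrary contents, clears all registers but the first, prints the $i$-th word in a recursive enumeration of $\mathcal L$, where $i$ is the content of the first register, and halts.

Assign distinct primes to the instructions and the registers, and let $d$ be the product of their squares. Call an integer valid if it is divisible by exactly one instruction prime, and not by its square. It then codes that instruction, with the exponents of the register primes as contents. One step of the machine multiplies a valid integer by a rational depending only on its class modulo $d$. Let $r_j$ be this rational times a fixed prime not dividing $d$; the extra factor excludes periodic points. Let $o_j$ be the letter printed, if any. The active classes are the valid ones whose instruction is not `halt', and the starting classes are the valid ones with the first instruction.
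\end{proof}

Let $K$ be a $Q$-group. We write $K^{\Z^3}$ for the group of all functions $\Z^3\to K$, and identify $K$ with the constant functions. The group $Q$ acts on values, and $z\in\Z^3$ acts by $f^z(x)=f(x+z)$. Put $W=K^{\Z^3}\rtimes(\Z^3\times Q)$.

\begin{lemma}\label{wire}
Let $p_1,\dots,p_l\in K$, and let $\mathcal R$ be a recursively enumerable set of words in the $p_i^q$ $(q\in Q)$, all trivial in $K$. Let $k,k'\in K$ be fixed by $Q$, and let $u\in K^{\Z^3}$ have value $[k,k']$ at $0$ and value $1$ elsewhere. Then there is a finite set $\mathcal F\subseteq K^{\Z^3}$, containing $u$ and the $p_i$, with the following property. Finitely many relations, true in $W$, between the elements of $\mathcal F$ and generators of $\Z^3\times Q$ imply that $u$ commutes with $Q$ and with every word of $\mathcal R$.
\end{lemma}

\begin{proof}
Take as alphabet the operations $x\mapsto xp_i^{\pm1}$ and $x\mapsto x^{q^{\pm1}}$, with $q$ in a finite generating set of $Q$. Write $x\cdot o$ for the result of an operation. Each word in the $p_i^q$ can be converted effectively into a sequence of operations which produces that word from $1$. Apply Lemma \ref{machine} to the sequences coming from $\mathcal R$, which we may assume non-empty.

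Join each active integer $n$ to $\sigma(n)$. The resulting graph is a forest, and each component contains at most one halting integer. The operations are permutations of $K$. So there is a function $b:\Z\to K$ which is trivial on halting integers and satisfies $b(\sigma(n))=b(n)\cdot o_j$ for $n$ in the active class $j$. The words of $\mathcal R$ are trivial in $K$, so $b$ is also trivial on starting integers.

Define $b_1,b_2\in K^{\Z^3}$ by $b_i(x_1,x_2,x_3)=b(x_i)$, and let $e_1,e_2,e_3$ be the standard basis of $\Z^3$. We take first a presentation of $\Z^3\times Q$, together with the relations saying that $u$ commutes with $Q$, each $p_i$ with $\Z^3$, and $b_i$ with $e_j$ for $j\ne i$. Put $B_i(n)=b_i^{ne_i}$. Consider the following finitely many pairs $(f,z)$:
$$\begin{array}{lll}
f=B_1(0)B_2(0)^{-1}, & z=(1,1,0); &\\
f=(B_1(j)\cdot o_j)\,B_2(r_jj)^{-1}, & z=(d,r_jd,0), & j\text{ active};\\
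f=B_1(j), & z=(d,0,0), & j\text{ starting or halting}.
\end{array}$$
In each case our relations imply that $f$ commutes with $e_3$. As a function, $f$ is trivial on $\Z z+\Z e_3$. Let $k_z$ have value $k$ on the line $\Z z$, and let $k'_z$ have value $k'$ on the line $\Z(z+e_3)$, both being trivial elsewhere. These lines meet only at $0$. So the relations
$$[k_z,z]=[k'_z,z+e_3]=[f,k_z]=[f,k'_z]=1,\qquad [k_z,k'_z]=u$$
are true in $W$, and we add them to our list. They imply that $f^{nz}=f^{n(z+e_3)}$ commutes with both $k_z$ and $k'_z$, and so with $u$, for every integer $n$.

Now work in any group where these relations hold, and let $C$ be the centraliser of $u$. It is normalised by $Q$, so the operations act on its right cosets. The inclusions $f^{nz}\in C$ say that $CB_1(n)=CB_2(n)$ for all $n$, that $CB_1(n)\cdot o_j=CB_2(\sigma(n))$ for $n$ in the active class $j$, and that $CB_1(n)=C$ for starting and halting $n$. Following the orbit of a starting integer which spells $w\in\mathcal R$, we obtain $Cw=C$.
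\end{proof}

We must next turn `commutes with $u$' into `is trivial'. Higman does this with an HNN extension. We use (b) instead.

\begin{prop}\label{main}
Let $V$ be a nilpotent $Q$-group generated as such by $v_1,\dots,v_r$. Let $\mathcal R$ be a recursively enumerable set of words in the $v_i^q$, all trivial in $V$. Then there exist a finitely presented nilpotent-by-abelian group $E$, a homomorphism $Q\to E$ and elements $\hat v_i\in E$ such that
\begin{enumerate}
\item $w(\hat v)=1$ for all $w\in\mathcal R$;
\item the subgroup generated by the $\hat v_i$ and the image of $Q$ has a homomorphism to $V\rtimes Q$ with $\hat v_i\mapsto v_i$ and $q\mapsto q$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $V$ have class at most $c$ and put $D=c^c$.

{\em Step 1: new relators.} Let $\Phi$ be the free nilpotent group of class $c$ on symbols $x_i^q$. Take further symbols $x_{i,k}^q$, for $0\le k\le D$, and interpret $x_{i,k}^q$ as the map $t\mapsto(x_i^q)^{\binom tk}$ from $\Z$ to $\Phi$. For $w\in\mathcal R$, let $w_1$ be the word obtained by writing $x_{i,1}^q$ for $v_i^q$. The map $t\mapsto w(x)^{-t}w_1(t)$ lies in $\cP_1(\Z,\Phi)$ and is trivial at $0$ and $1$. By Lemma \ref{loop} it is represented by a word $w_2$ which is a product of conjugates of symbols with $k\ge2$ and their inverses. We can find $w_2$ by a search, because (b) shows that an element of $\cP_D(\Z,\Phi)$ is determined by its values at $0,\dots,cD$.

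The words $\tilde w=w_1w_2^{-1}$ thus form a recursively enumerable set. For any integer $t$, the substitution $x_{i,k}\mapsto v_i^{\binom tk}$ sends $\tilde w$ to $w(v)^t=1$.

{\em Step 2: a model.} Let $H$ be the group of affine maps
$$(\xi,\eta)\mapsto(\xi+\alpha\eta+\beta,\ \eta+\zeta)\qquad(\alpha,\beta\in\Z^n,\ \zeta\in\Z)$$
of $\Z^n\times\Z$. It has class $2$. Put $K=\cP_D(\Z^{n+1},V)\rtimes H$, with $Q$ acting on values and fixing $H$. The linear parts of $H$ stabilise a series of length $2$ in $\Z^{n+1}$, and so one of length $k+1$ in its $k$-th tensor power. By (c), $K$ is nilpotent of class at most $c_0=c(cD+1)^2+2$. This bound does not depend on $n$, and we now fix $n=c_0D+1$.

For $1\le s\le n$, let $z_s\in H$ be the translation whose action on functions replaces $\xi_s$ by $\xi_s+1$. It is a commutator in $H$. Let $u_s\in K^{\Z^3}$ have value $z_s$ at $0$ and be trivial elsewhere.

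Let $\delta:\Z^3\to\Z$ be the characteristic function of $\{0\}$. For integer-valued polynomials $\phi,\psi$ in $\xi$ of degree at most $D$, raising $v_i$ pointwise to the power $\phi+\delta\psi$ gives an element $v_i^{[\phi+\delta\psi]}$ of $K^{\Z^3}$. These elements form a finitely generated abelian group $J_i$ normalised by the $u_s$. The group $L_i=\langle J_i,u_1,\dots,u_n\rangle$ is finitely generated and nilpotent, so is finitely presented. For $\epsilon\in\Z^n$ put
$$a_{i,k}(\epsilon)=v_i^{\left[\binom{\epsilon\cdot\xi}k\right]},\qquad
a'_{i,k}(\epsilon)=v_i^{\left[\binom{\epsilon\cdot\xi+\delta}k\right]}.$$
These are maps $\Z^n\to J_i$ of degree at most $D$, and
\begin{equation}\label{conj}
a'_{i,k}(\epsilon)=a_{i,k}(\epsilon)^{u_s}\qquad\text{whenever }\epsilon_s=1.
\end{equation}
Each $a_{i,k}(\epsilon)$ is a constant function on $\Z^3$. By Step 1, the substitution $x_{i,k}\mapsto a_{i,k}(\epsilon)$ gives $\tilde w(a(\epsilon))=1$ in $K$.

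{\em Step 3: the group $E$.} For each $s$, apply Lemma \ref{wire} to $u_s$ and the words $\tilde w(a(\epsilon))$ with $w\in\mathcal R$ and $\epsilon\in\{0,1\}^n$. Let $\mathcal F$ consist of all the functions so obtained together with finite generating sets for the $J_i$. To the relations so obtained add, for each $i$, a finite presentation of $L_i$ on the generators $\mathcal F\cap L_i$.

The $(\Z^3\times Q)$-subgroup $V_0$ of $K^{\Z^3}$ generated by $\mathcal F$ has class at most $c_0$. Apply Theorem B to it, obtaining $S$, $Y$ and $\pi$. Choose preimages in $Y$ for the elements of $\mathcal F$, and in $S$ for the generators of $\Z^3\times Q$. Let $E$ be the quotient of $S$ obtained by imposing our finitely many relations on these preimages. Then $E$ is finitely presented and nilpotent-by-abelian. The relations are true in $W$, so $\pi$ factors through $E$. The image $\hat Y$ of $Y$ in $E$ is normal and has class at most $c_0$. We have homomorphisms $Q\to E$ and $L_i\to\hat Y$. Let $\hat v_i$ be the image of $v_i^{[\delta]}$. In $W$, the $v_i^{[\delta]}$ and $Q$ generate a copy of $V\rtimes Q$, and this proves part 2.

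{\em Step 4: the relators hold.} Regard $a_{i,k}$ and $a'_{i,k}$ as maps into $\hat Y$. By (a), they and their $Q$-conjugates belong to the group $\cP_D(\Z^n,\hat Y)$, and hence so do $\tilde w(a)$ and $\tilde w(a')$. Let $\epsilon\in\{0,1\}^n$ be non-zero and choose $s$ with $\epsilon_s=1$. In $E$, the element $u_s$ commutes with $Q$ and with $\tilde w(a(\epsilon))$. So (\ref{conj}) gives
$$\tilde w(a'(\epsilon))=\tilde w(a(\epsilon))^{u_s}=\tilde w(a(\epsilon)).$$
Since $n>c_0D$, it follows from (b) that $\tilde w(a'(0))=\tilde w(a(0))$. For $k\ge2$ we have $a_{i,k}(0)=a'_{i,k}(0)=1$, so $w_2$ is trivial on both sides. Also $a_{i,1}(0)=1$ and $a'_{i,1}(0)=\hat v_i$. Thus $w(\hat v)=1$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Only the sufficiency needs proof. Let $G=\langle g_1,\dots,g_r\rangle$ be recursively presented, and let $N$ be a nilpotent normal subgroup with $Q=G/N$ abelian. By the Kaloujnine-Krasner theorem, $G$ embeds in the unrestricted wreath product $N^Q\rtimes Q$. Write $g_i=v_iq_i$ with $v_i\in N^Q$ and $q_i\in Q$, and let $V$ be the $Q$-subgroup generated by the $v_i$. It is nilpotent.

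Moving the $q_i$ to the right rewrites each defining relator of $G$, effectively, as a word in the $v_i^q$ followed by a word in the $q_i$. The first is trivial in $V$ and the second in $Q$. Apply Proposition \ref{main} to the words of the first kind. By part 1, $g_i\mapsto\hat v_iq_i$ defines a homomorphism $G\to E$, and by part 2 it is injective.
\end{proof}

\begin{proof}[Proof of the Corollary]
For part 1, let $G$ be recursively presented, with a nilpotent-by-abelian normal subgroup $G_0$ of finite index. Then $G_0$ embeds in a group $E$ as in Theorem A, and $G$ embeds in the finitely presented soluble group $E\wr(G/G_0)$.

For part 2, enumerate all recursive presentations, adjoin to each the law of class $c$, and form the direct sum $G=\langle g_1,g_2,\dots\rangle$ of the resulting groups. It is recursively presented. Let $K=\cP_1(\Z,G)\rtimes\langle z\rangle$, where $z$ acts by $f^z(t)=f(t+1)$; this is nilpotent by (c). Let $Q=\langle x\rangle$ act on $K^{\Z}$ by the shift. Define $b,u\in K^{\Z}$ by letting $b(j)$ be the map $t\mapsto g_j^t$ for $j\ge1$ and $u(0)=z$, all other values being trivial. Then $[b^{x^j},u]$ has value $g_j$ at $0$ and is trivial elsewhere. Apply Proposition \ref{main} to the $Q$-group generated by $b$ and $u$, and to the relators of $G$ written in these commutators. This embeds $G$ in $E$. Finally, every countable abelian group embeds in a direct sum of countably many copies of $\mathbb Q\oplus\mathbb Q/\Z$, which is recursively presented.
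\end{proof}

\section{Proof of Theorem B}

Write $Q=Q_0\times F$ with $Q_0$ free abelian and $F$ finite. Choose a finite $F$-invariant set $X$ generating $V$ as a $Q_0$-group. Take $R$, $\Theta$, $\tau$ and $\Lambda$ from Lemma \ref{ring}, with $\kappa=c(c+1)+1$. Fix a translation-invariant total order on $Q_0$. For $v\in X$ and $\rho\in R$ with $\tau(\rho)=\sum n_qq$, put
$$y_v(\rho)=\prod_{q\in Q_0}(v^q)^{n_q},$$
with the factors in increasing order of $q$. On any finite set of arguments, $y_v$ agrees with a finite product of homomorphisms, so $y_v\in\cP_1(R,V)$ by (a). Also $y_v(0)=1$, $y_v(1)=v$ and $y_v(\rho q)=y_v(\rho)^q$ for $q\in Q_0$.

Put $m=(c+1)(2c+1)$ and $\Omega=R^m\times R$. For $\xi\in R^m$ and $T\subseteq\{1,\dots,m\}$, write $\xi_T=\sum_{s\in T}\xi_s$. Let $U$ be the group of affine maps
$$u(\alpha,\beta,\zeta):(\xi,\eta)\mapsto(\xi+\alpha\eta+\beta,\ \eta+\zeta)\qquad(\alpha,\beta\in R^m,\ \zeta\in R)$$
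of $\Omega$. It is the semidirect product of the abelian normal subgroup $A=\{u(\alpha,\beta,0)\}$ and the subgroup $A_0=\{u(0,0,\zeta)\}$. Its derived group is the central subgroup $\{u(0,\beta,0)\}$.

Let $\Theta_1$ be a second copy of $\Theta$ and put $\Delta=\Theta\times\Theta_1\times Q$. This acts on $\Omega$: the group $\Theta$ multiplies $\xi$, the group $\Theta_1$ multiplies $\eta$, and $Q$ multiplies $\xi$ through its projection to $Q_0$. Put $\Gamma=U\rtimes\Delta$. It acts on $V$ through $Q$, and on the group $V^\Omega$ of all functions by $f^\gamma(\omega)=f(\omega\gamma^{-1})^\gamma$.

Define $y_{v,T}\in V^\Omega$ by $y_{v,T}(\xi,\eta)=y_v(\xi_T)$. Let $P_T$ be the subgroup generated by the $y_{v,T}^\theta$ with $v\in X$ and $\theta\in\Theta$, and let $P$ be generated by all the $P_T$. The groups $\Theta_1$ and $Q_0$ fix each $y_{v,T}$, and $F$ permutes these elements. So $\Delta$ normalises $P$.

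\begin{lemma}
The groups $P\rtimes\Delta$ and $\Gamma$ are finitely presented.
\end{lemma}

\begin{proof}
It suffices to treat $P\rtimes\Theta$ and $U\rtimes(\Theta\times\Theta_1)$, and we apply Lemma \ref{fp}.

We may regard $P$ as a subgroup of $\cP_1(R^m,V)$. By (c), the module $P/P'$ has a finite series whose factors are sections of modules $\Hom((R^m)^{\otimes k},\gamma_j/\gamma_{j+1})$ with $k\le c$. On these, $\theta$ acts through the unit $\theta^{-1}\otimes\dots\otimes\theta^{-1}$ of the ring $R^{\otimes k}$. If $-\chi\notin\Lambda_c$ then, by part 3 of Lemma \ref{ring}, each factor is annihilated by an element $1+\sum n_\theta\theta$ with all $\chi(\theta)>0$. The product of these elements has the same form and annihilates $P/P'$. Thus $\Sc(P/P')\subseteq-\Lambda_c$, which is $(c+1)$-tame since $\kappa\ge c(c+1)$.

Conjugation by $(\theta,\theta_1)$ sends $u(\alpha,\beta,\zeta)$ to $u(\alpha\theta\theta_1^{-1},\beta\theta,\zeta\theta_1)$. So $U/U'$ is a finitely generated module, $U$ is a finitely generated $(\Theta\times\Theta_1)$-group, and every element of $\Sc(U/U')$ has the form $(\chi,-\chi)$ or $(0,\chi)$ with $\chi\in\Lambda$. Suppose that at most three such elements have sum zero. As $\Lambda$ is $3$-tame, the first coordinate shows that those of the first kind are zero, and the second coordinate then shows that the rest are zero. So $\Sc(U/U')$ is $3$-tame.
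\end{proof}

Define $S$ to be the quotient of the amalgamated product $(P\rtimes\Delta)*_\Delta\Gamma$ by the relations
$$[y_{v,T},u(0,0,1)]=1,\qquad[y_{v,T},u(\alpha,0,0)]=1,$$
where $\alpha$ runs over a finite generating set of the $R$-module $\{\alpha:\alpha_T=0\}$. Then $S$ is finitely presented. The relations hold in $V^\Omega\rtimes\Gamma$, so there is a homomorphism $\pi:S\to V^\Omega\rtimes\Gamma$, which is injective on $P$ and on $\Gamma$. Let $Y$ be the normal closure of $P$ in $S$, so that $S=Y\rtimes\Gamma$.

Conjugating the relations by $\Theta_1$ shows that $y_{v,T}$ commutes with $A_0$ and with every $u(\alpha,0,0)$ having $\alpha_T=0$. It therefore commutes with their commutators. Conjugating by $\Theta$, we find that, in $S$,
\begin{equation}\label{cent}
P_T\text{ is centralised by }A_0\text{ and by }A_T=\{u(\alpha,\beta,0):\alpha_T=\beta_T=0\}.
\end{equation}
In particular, $A_0\Delta$ normalises $P$, and so $Y$ is generated by the $A$-conjugates of $P$.

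If $J$ is disjoint from $T$ and $|J|=c+1$, then (b) gives the following relations in $P$:
\begin{equation}\label{cube}
\text{each of the }y_{v,T\cup J'}^\theta\ (J'\subseteq J)\text{ is a word in the others.}
\end{equation}
Applied to the largest of these sets, (\ref{cube}) shows that $Y$ is generated by the $A$-conjugates of the $P_T$ with $|T|\le c$. Applied to the smallest, it shows the same for the $P_T$ with $|T|>c$.

\begin{lemma}
$Y$ is nilpotent of class at most $c$.
\end{lemma}

\begin{proof}
For $I\subseteq\{1,\dots,m\}$, let $P(I)$ be generated by the $P_T$ with $T\subseteq I$, and let $A^I$ consist of the $u(\alpha,\beta,0)$ with $\alpha_s=\beta_s=0$ for all $s\in I$. By (\ref{cent}), $A^I$ centralises $P(I)$.

Suppose that $|I|\le m-c-1$. We claim that $Y$ is generated by the subgroups $P_T^a$ with $|T|\le2c+1$ and $a\in A^I$. Start with the generating subgroups $P_T^a$ having $|T|\le c$ and $a\in A$. When $T\subseteq I$, choose $J$ disjoint from $I$ and use (\ref{cube}) to replace $T$ by the sets $T\cup J'$ with $J'$ non-empty. All the sets which remain have size at most $2c+1$ and are not contained in $I$. For such a set $T$ we have $A=A_TA^I$, so by (\ref{cent}) we may take $a\in A^I$. This proves the claim.

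Write $Z_j$ for the terms of the upper central series of $Y$; they are normal in $S$. We show by downward induction on $j$, for $1\le j\le c+1$, that
$$\gamma_j(P(I))\le Z_{c+1-j}\qquad\text{whenever }|I|\le j(2c+1).$$
For $j=c+1$ this holds because $P$ has class at most $c$. Let $j\le c$, so that $|I|\le m-c-1$, and let $g\in\gamma_j(P(I))$. Take a generator $p^a$ of $Y$ as in the claim, with $p\in P_T$. As $a$ fixes $g$, we have $[g,p^a]=[g,p]^a$. But $[g,p]\in\gamma_{j+1}(P(I\cup T))$, which lies in $Z_{c-j}$ by induction. So $g\in Z_{c+1-j}$.

The case $j=1$ shows that $P_T\le Z_c$ when $|T|\le c$. The conjugates of these subgroups generate $Y$, and so $Y=Z_c$.
\end{proof}

\begin{lemma}
$YU$ is nilpotent.
\end{lemma}

\begin{proof}
We use Hall's criterion \cite{hall58}: if $L$ is normal in $H$, and both $L$ and $H/L'$ are nilpotent, then $H$ is nilpotent.

As a $\Z A$-module, $Y/Y'$ is generated by the images $y$ of the elements $y_{v,T}^\theta$ with $|T|>c$. Fix one, choose distinct $s_0,\dots,s_c\in T$, and let $a_0,\dots,a_c\in A$. Modulo $A_T$, each $a_i$ equals an element $a_i'$ supported on the single coordinate $s_i$. As $A$ is abelian, (\ref{cent}) gives
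$$y\prod_i(a_i-1)=y\prod_i(a_i'-1).$$
By (\ref{cube}), $y$ is an integral combination of images of elements $y_{v,T'}^\theta$, where each $T'$ omits some $s_i$. Such an element is fixed by $a_i'$, so the right side is zero. Thus $A$ acts nilpotently on $Y/Y'$, and $YA$ is nilpotent.

The abelianisation of $YA$ is generated by the images of $P$ and $A$. Since $A_0$ centralises $P$ and $[A,A_0,A_0]=1$, the abelian group $A_0$ acts nilpotently on this abelianisation. So $YU=YAA_0$ is nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem B]
The quotient $S/YU\cong\Delta$ is abelian, so $S$ is nilpotent-by-abelian. It remains to find $V\rtimes Q$ in $\pi(S)$. For non-empty $T$, the function $(\xi,\eta)\mapsto y_v(1+\xi_T)$ is a conjugate of $y_{v,T}$ by a translation in $U$, and so lies in $\pi(Y)$. By (b), the constant function $y_v(1)=v$ is a word in these functions. The subgroup $Q$ of $\Gamma$ acts on the constant functions as it does on $V$. Hence $\pi(Y)$ contains all constant functions, and these, together with $Q$, generate a copy of $V\rtimes Q$.
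\end{proof}

\end{document}
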